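# UNIFORM NONVANISHING OF THE CENTRAL CRITICAL VALUE OF THE TRIPLE PRODUCT $L$-FUNCTION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $N>1$ be square free and let $\ell$ be a sufficiently large prime. For every pair of newforms $f_1,f_2$ of large weights $k_1,k_2$ whose levels divide $N$ and are not coprime, we find at least $c\min(k_1,k_2)^2$ newforms $f_3$ of level dividing $N\ell$ and of balanced weight with $L(\frac12,f_1\times f_2\times f_3)\neq0$. The constant $c>0$ depends only on $N$ and $\ell$. For comparable weights this is a positive proportion of the possible $f_3$, uniformly in the pair. The proof is $p$-adic and uses no moments of $L$-functions.

## Introduction

Let $f_1,f_2,f_3$ be newforms with trivial character. Their weights $k_i$ are called *balanced* if each is smaller than the sum of the other two. In this range the central value of Garrett's triple product $L$-function [9] is governed by a trilinear period on a definite quaternion algebra, as Harris and Kudla showed [12]. Gross and Kudla [10] made the relation explicit in weight 2. Böcherer and Schulze-Pillot [3] did so for all balanced weights and for square free levels that need not be equal. These formulas exhibit the central value as a square times a nonzero factor. They leave open how often the square is different from zero, which is expected to happen almost always when the root number is $+1$.

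The usual approach to this question is by averaging. Feigon and Whitehouse [7] and Guan [11] evaluated first moments exactly. For one given form of level $N$, Guan obtains $\gg N^{3/4-\varepsilon}$ nonvanishing values among the roughly $N^2$ pairs of companions. Nelson and Venkatesh [19] evaluated averages of Gross–Prasad periods in which the form on the larger group is fixed. Uniformity in two forms of large weight is harder to reach. For level 1 and $k_3=k_1+k_2$, Huang [14] obtains $k_3^{1-o(1)}$ nonvanishing values, assuming the generalized Riemann hypothesis and the Ramanujan conjecture.

We prove an unconditional lower bound of the true order of magnitude for *each individual pair* $f_1,f_2$ of comparable weights. If both weights are about $k$, there are about $k^2$ forms $f_3$ of bounded level and balanced weight, and the typical analytic conductor is about $k^8$. Theorem 5.3 shows that a positive proportion of these $f_3$ give a nonzero central value. It also allows the level of $f_3$ to grow through powers of a prime, and so applies to forms of weight 2 as well. For $f_1=f_2$ it gives simultaneous nonvanishing of $L(\frac12,f_3)$ and $L(\frac12,\mathrm{Sym}^2f_1\times f_3)$.

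The argument takes place over the Iwasawa algebra of a congruence subgroup of $PGL_2(\mathbf Z_p)$. Modules over this algebra have characteristic varieties in an affine 3-space of characteristic $p$. A Hecke eigenspace is supported on $p+1$ lines, the common zeros of two explicit polynomials $Q_0,Q_1$ (Section 2). Products of two eigenforms therefore lead to the planes spanned by two of these lines. In Section 3 we show that the symbols of the Hecke operators are algebraic over $\mathbf F_p[Q_0,Q_1]$. In Section 4 we deduce that an ideal of colength $n$ in the Hecke algebra imposes an equation of degree $O(\sqrt n)$ in $Q_0,Q_1$. No such equation holds identically on one of the planes, and a comparison of degrees in Section 5 gives $\sqrt n\gg k$.

Several ingredients come from earlier work. Iwasawa algebras were used to count forms of growing weight by Marshall [17] and Fu [8], and their microlocalisation was developed by Ardakov and Wadsley [1]. The link between the Casimir operator and Sen's theory is due to Dospinescu, Paškūnas and Schraen [6]. The idea of extracting several equations from one Casimir symbol is Sorgdrager's [23]; see also [4] for bounds of the type of Proposition 2.3. Lemma 4.1 adapts the determinant of Sato and Kashiwara [21]. Linear independence of translates has been used to count nonzero periods in [18] and [24]. The new steps are Propositions 3.3 and 4.3 and their application in Section 5.

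*Notations.* $L$-functions are normalized to have center $\frac12$; this is the point $\frac12(k_1+k_2+k_3)-1$ of [3]. Filtrations are decreasing, and the leading term of $x$ in the associated graded object is its *symbol* $\sigma(x)$. The letters $c,C,\gamma$ denote positive constants that may change from line to line. They never depend on the forms $f_i$.

## 1. $p$-adic automorphic forms

Fix a square free $N>1$, a prime $q\mid N$, a prime $p\ge5$ not dividing $N$, and a prime $\ell\nmid Np$. Let $B$ be the quaternion algebra ramified at $q$ and $\infty$, and put $G=B^\times/\mathbf G_m$. Choose Eichler orders $R_{N\ell}\subset R_N$ of reduced discriminants $N\ell$ and $N$. Identify $G(\mathbf Q_p)$ with $PGL_2(\mathbf Q_p)$. We write $K_0=PGL_2(\mathbf Z_p)$, let $K_r$ be its principal congruence subgroup of level $p^r$, and put $K=K_1$.

For $L\in\{N,N\ell\}$ let $U_L\subset G(\mathbf A_f)$ be the image of the product of the local unit groups of $R_L$ away from $p$, and set
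$$\mathcal X=\mathcal X_L=G(\mathbf Q)\backslash G(\mathbf A_f)/U_L .$$
The group $K_0$ has finitely many orbits on $\mathcal X$, with finite stabilizers, and $K$ acts freely.

Call a function $\varphi$ on $\mathcal X$ *algebraic of level $r$ and degree $\le n$* if, for each $x$, the function $g\mapsto\varphi(xg)$ on $K_r$ is a polynomial $P_x$ of degree $\le n$ in the entries of $\mathrm{Ad}(g)$. Fix an isomorphism $\overline{\mathbf Q}_p\simeq\mathbf C$. Sending $\varphi$ to $(x,g_\infty)\mapsto P_x(x_p^{-1}g_\infty)$ identifies the algebraic functions of level $r$ with the $G(\mathbf R)$-finite functions on $G(\mathbf Q)\backslash G(\mathbf A)/U_LK_r$. This identification respects products and the Hecke operators away from $N\ell p$.

By the Jacquet–Langlands correspondence [15], this space is a direct sum of Hecke eigenspaces. At most two of them are spanned by characters, namely $1$ and the composite $\chi$ of the reduced norm with the quadratic character of conductor $p$. We assign weight 2 to these. The others belong to newforms with trivial character and level dividing $Lp^{2r}$. In weight $k$ the functions have degree $(k-2)/2$, and $G(\mathbf R)$ acts by a multiple of its irreducible representation of dimension $k-1$. A newform whose level divides $L$ and is divisible by $q$ is unramified at $p$, so its eigenspace has dimension at least
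$$(k-1)p^r. \tag{1.1}$$

Let $\mathfrak x_1=\mathrm{diag}(1,-1)$ and let $\mathfrak x_2,\mathfrak x_3$ be the standard nilpotent elements of $\mathfrak{sl}_2(\mathbf Z_p)$. The Casimir operator
$$\Delta=\mathfrak x_1^2+2\mathfrak x_2\mathfrak x_3+2\mathfrak x_3\mathfrak x_2$$
acts in weight $k$ by $(k-1)^2-1$. Let $\mathcal P_n$ be the space of $\mathbf Q_p$-valued algebraic functions of level $0$ and degree $\le n$. Counting newforms gives
$$\dim\bigl(\text{algebra generated by $\Delta$ and the Hecke operators on }\mathcal P_n\bigr)=O(n^2). \tag{1.2}$$

Put $\Lambda=\mathbf Z_p[[K]]$ and $b_i=\exp(p\mathfrak x_i)-1\in\Lambda$. The ring $\Omega=\Lambda/p$ is local. The powers of its maximal ideal $\mathfrak n$ have associated graded ring
$$S=\mathbf F_p[X_1,X_2,X_3]=\mathrm{Sym}(\mathfrak{sl}_2(\mathbf F_p)),\qquad X_i=\sigma(b_i).$$
For rational $w>1$ let $D_w$ be the completion of $\Lambda[1/p]$ for
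$$\nu_w\Bigl(\sum c_\alpha b^\alpha\Bigr)=\min_\alpha\,\bigl(w\,\mathrm{ord}_p(c_\alpha)+|\alpha|\bigr).$$
By [22, §4] this is a valuation with graded ring $S[\pi^{\pm1}]$, where $\pi=\sigma(p)$. Moreover $D(K)=\varprojlim D_w$ is the algebra of locally analytic distributions on $K$.

Let $M=M_L$ be the module of $\mathbf Z_p$-valued measures on $\mathcal X$. It is free over $\Lambda$, with a basis of Dirac measures $\delta_x$ indexed by $\mathcal X/K$. The space of distributions on $\mathcal X$ is $D(K)\otimes_\Lambda M$, and we extend $\nu_w$ to it by means of this basis.

**Lemma 1.1** *For every $w$ there are $w'>w$ and $\gamma,C>0$ such that each distribution $\mu$ annihilating $\mathcal P_n$ satisfies*
$$\nu_w(\mu)/w\ \ge\ \nu_{w'}(\mu)/w'+\gamma n-C .$$
*In particular, a distribution annihilating all the $\mathcal P_n$ is zero.*

*Proof.* Averaging over the finite stabilizers, we may replace $\mathcal X$ by $K_0$. The adjoint representation embeds $K_0$ as a compact submanifold of $\mathbf Z_p^9$, and there is a locally analytic retraction onto it. Hence push-forward of distributions is continuous and has a continuous left inverse.

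By Amice's theorem the image of $\mu$ corresponds to an analytic function $F$ on the open unit polydisc. The hypothesis says that $F$ vanishes to order $>n$ at the origin. Thus for suitable radii $\rho<\rho'<1$ and suitable $w'$,
$$p^{-\nu_w(\mu)/w}\le C|F|_\rho\le C(\rho/\rho')^n|F|_{\rho'}\le C'(\rho/\rho')^np^{-\nu_{w'}(\mu)/w'}.\qquad\square$$

Let $T=T_L\subset\mathrm{End}_\Lambda(M)$ be the closed $\mathbf Z_p$-algebra generated by the transposes of the Hecke operators. It is semilocal, and it is reduced and $p$-torsion free by Lemma 1.1. It carries a continuous two-dimensional Galois pseudocharacter whose Frobenius traces are the Hecke operators. It is therefore Noetherian [5]. Let $\mathfrak r=(p,t_1,\dots,t_s)$ be its Jacobson radical.

A power of $\mathfrak r$ maps $M$ into $(p,b_1,b_2,b_3)M$. Hence the ring $\mathcal H$ of power series over $\mathbf Q_p$ converging on the open unit polydisc in $Y_1,\dots,Y_s$ acts on every $D_w\otimes M$, with $Y_i$ acting as $t_i$. The next lemma is a variant of [6] that includes the Eisenstein maximal ideals.

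**Lemma 1.2** *There is a monic polynomial $\Phi$ over $\mathcal H$ such that $\Phi(\Delta)$ annihilates $D(K)\otimes M$.*

*Proof.* Let $T'$ be the quotient of $T$ by a minimal prime. After replacing $T'$ by a finite extension, the pseudocharacter is the trace of a semisimple representation over the fraction field. The trace form on the span of its image is nondegenerate. So the representation is continuous and stabilizes a finitely generated $T'$-module of rank two. Blowing up, we find an integral scheme $Z$, projective and surjective over $\mathrm{Spec}\,T'$, on which this module modulo torsion is locally free.

The Sen polynomial at $p$ of the resulting family has analytic coefficients on the rigid generic fibre $Z^{\rm rig}$ (see [2], [6]). Let $\zeta$ be its discriminant minus 1. At a point above an eigenform of weight $k$ the Hodge–Tate weights differ by $k-1$, so there $\zeta$ equals the eigenvalue of $\Delta$.

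The ring $\Gamma(Z,\mathcal O_Z)$ is finite over $\mathbf Z_p[[Y]]$. By flat base change and rigid GAGA, the ring of functions on $Z^{\rm rig}$ is $\Gamma(Z,\mathcal O_Z)\otimes_{\mathbf Z_p[[Y]]}\mathcal H$. Hence $\zeta$ is a root of a monic polynomial over $\mathcal H$. Let $\Phi$ be the product of these polynomials over all minimal primes. Then $\Phi(\Delta)$ kills every eigenform in every $\mathcal P_n$, and Lemma 1.1 applies. $\square$

## 2. The Casimir operator

### 2.1. Lifting to characteristic zero

Let $M'$ be $M$, or its direct summand $M_{\mathfrak m}$ for a maximal ideal $\mathfrak m$ of $T$. Write $\overline M{}'=M'/p$. Given finitely many $y_i\in\mathfrak r$, we view $M'$ as a $\Lambda[[Y]]$-module, the central variable $Y_i$ acting as $y_i$.

Give $b_i,Y_i,p$ the weights $1,u_i,w$, where the $u_i$ are positive rationals. The corresponding completion $\Lambda_{u,w}$ of $\Lambda[[Y]][1/p]$ has graded ring $S[Y,\pi^{\pm1}]$. We filter
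$$M'_{u,w}=\Lambda_{u,w}\otimes_{\Lambda[[Y]]}M'$$
as a quotient of the free module on a $\Lambda$-basis of $M'$. The natural map $D_w\otimes M'\to M'_{u,w}$ does not lower weights, and it intertwines $y_i$ with $Y_i$.

The same construction modulo $p$ gives the filtration
$$\mathrm{Fil}_u^j\overline M{}'=\sum_\beta y^\beta\,\mathfrak n^{\lceil j-u\cdot\beta\rceil}\overline M{}'\qquad(\mathfrak n^i=\Omega\text{ for }i\le0). \tag{2.1}$$
Its associated graded $S[Y]$-module is denoted by $\mathrm{gr}_u\overline M{}'$.

**Lemma 2.1**

(a) *For fixed $u$ and all large $w$ one has $\mathrm{gr}\,M'_{u,w}=(\mathrm{gr}_u\overline M{}')[\pi^{\pm1}]$.*

(b) *There is a constant $C$ with the following property. If all $u_i$ equal a number $u\ge C$ and $w\ge Cu$, then $\mathrm{gr}\,M'_{u,w}$ has $\mathrm{gr}(\overline M{}'/(y)\overline M{}')[\pi^{\pm1}]$ as a quotient, the last filtration being $\mathfrak n$-adic.*

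*Proof.* (a) Take the beginning $F_2\to F_1\to F_0$ of a graded free resolution of $\mathrm{gr}_u\overline M{}'$, with $F_0$ free on the chosen basis. By completeness it lifts to a filtered resolution of $\overline M{}'$ over $\Omega[[Y]]$. Since $M'$ has no $p$-torsion, it lifts further to a resolution of $M'$ over $\Lambda[[Y]]$.

For large $w$, multiples of $p$ do not affect the symbols of the finitely many matrix entries. The associated graded complex over $S[Y,\pi^{\pm1}]$ is then exact in the middle. So the presentation of $M'_{u,w}$ is strict, which is the assertion.

(b) Filter $\overline M{}'$ first by the powers of $(Y)$, and then filter each graded piece $\mathfrak n$-adically. This gives a bigraded $S[Y]$-module $\mathcal G$ whose part of $Y$-degree zero is $\mathrm{gr}(\overline M{}'/(y)\overline M{}')$. Lift a bigraded resolution of $\mathcal G$ successively to $\Omega[Y]$, to $\Omega[[Y]]$ and to $\Lambda[[Y]]$.

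Each correction term in a matrix entry either has the same $Y$-degree and larger $b$-degree, or has larger $Y$-degree, or is divisible by $p$. For $u\ge C$ and $w\ge Cu$ all of these have larger weight. As in (a), we get $\mathrm{gr}\,M'_{u,w}=\mathcal G[\pi^{\pm1}]$. $\square$

### 2.2. The symbol of $\Delta$

We have $p\mathfrak x_i=\log(1+b_i)$. For $w=w_m=p^m(p-1)$, exactly two terms of this series have least weight, namely those of degrees $p^m$ and $p^{m+1}$. Hence
$$\sigma(\mathfrak x_i)=\pi^{-m-1}\bigl(X_i^{p^m}+\pi^{-1}X_i^{p^{m+1}}\bigr).$$
Put
$$Q_0=X_1^2+4X_2X_3,\qquad Q_1=X_1^{p+1}+2X_2X_3^p+2X_3X_2^p,\qquad A=\mathbf F_p[Q_0,Q_1]\subset S .$$
Substitution gives
$$\sigma(\Delta)=\pi^{-2m-2}\bigl(Q_0^{p^m}+2\pi^{-1}Q_1^{p^m}+\pi^{-2}Q_0^{p^{m+1}}\bigr),\qquad \frac{\nu_{w_m}(\Delta)}{w_m}=\frac2{p-1}-2m-2. \tag{2.2}$$

The quadratic form $Q_0$ has $p+1$ isotropic lines defined over $\mathbf F_p$. We call them the *rational lines*. The group $PGL_2(\mathbf F_p)$ fixes $Q_0$ and $Q_1$, and it permutes the rational lines as it permutes $\mathbf P^1(\mathbf F_p)$.

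**Lemma 2.2** *The common zero set of $Q_0$ and $Q_1$ is the union of the rational lines. The restrictions of $Q_0$ and $Q_1$ to a plane spanned by two rational lines are algebraically independent.*

*Proof.* The value $Q_1(\xi)$ is the scalar product of $\xi$ with its Frobenius image. At a common zero these two vectors span a totally isotropic subspace, so they are proportional. This proves the first assertion.

For the second we may take the plane $X_1=0$. There $Q_0=4X_2X_3$ and $Q_1=2X_2X_3(X_2^{p-1}+X_3^{p-1})$, so $X_2$ and $X_3$ are algebraic over the field generated by $Q_0,Q_1$. $\square$

**Proposition 2.3** *The $S$-module $\mathrm{gr}(M/\mathfrak rM)$ is supported on the rational lines. In particular, $\dim M/(\mathfrak r,\mathfrak n^n)M=O(n)$.*

*Proof.* Apply Lemma 2.1(b) to $y_i=t_i$, with $w=w_m$ and $u=w_m/C$. The variables $Y_i$ then range over a polydisc of radius $p^{-1/C}$, which does not depend on $m$. The coefficients of the polynomial $\Phi$ of Lemma 1.2 therefore have weight at least $-C'w_m$, with $C'$ independent of $m$.

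By (2.2), for large $m$ the symbol of $\Phi(\Delta)$ is a power of $\sigma(\Delta)$. This power annihilates $\mathrm{gr}\,M_{u,w}$, hence also $\mathrm{gr}(M/\mathfrak rM)[\pi^{\pm1}]$. So every prime in the support of $\mathrm{gr}(M/\mathfrak rM)$ contains the coefficients of $\sigma(\Delta)$ with respect to $\pi$. It therefore contains $Q_0$ and $Q_1$. $\square$

## 3. The symbols of the Hecke operators

### 3.1. Slopes

The $\mathfrak n$-adic order is a valuation $\nu$ on the Noetherian domain $\Omega$. Let $\mathcal F$ be the completion of its skew field of fractions. The ring $\mathrm{gr}\,\mathcal F$ is commutative: it arises from $S$ by inverting the nonzero homogeneous elements.

A *norm* on a finite dimensional left $\mathcal F$-space $V$ will mean a function $\nu:V\to\frac1e\mathbf Z\cup\{\infty\}$, for some $e$, which is finite away from $0$ and satisfies
$$\nu(x+x')\ge\min(\nu(x),\nu(x')),\qquad\nu(\lambda x)=\nu(\lambda)+\nu(x).$$
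Norms have orthogonal bases, and any two norms differ by a bounded amount.

An automorphism $a$ of $V$ has *slope* $s\in\mathbf Q$ if $\nu(a^nx)-\nu(x)-ns$ is bounded for $x\neq0$ and $n\in\mathbf Z$. A nilpotent endomorphism has slope $\infty$. A norm is *adapted* to $a$ if $\nu(ax)=\nu(x)+s$ for all $x$. If finitely many commuting automorphisms $a_i$ have slopes $s_i$, then
$$x\longmapsto\min_\beta\,\bigl(\nu(a^\beta x)-\beta\cdot s\bigr), \tag{3.1}$$
with $\beta$ running over all integer vectors, is a norm adapted to all of them.

We also use the Dieudonné determinant. Its symbol is well defined because $\mathrm{gr}\,\mathcal F$ is commutative. Suppose that $a$ raises a norm by at least $s$, and let $\bar a$ be the induced map of degree $s$ on $\mathrm{gr}\,V$. Gaussian elimination shows that
$$\nu(\det a)=s\dim V\iff \bar a\text{ is invertible},\qquad\text{and then }\ \sigma(\det a)=\det\bar a. \tag{3.2}$$

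**Lemma 3.1** *Let $\mathcal T$ be a commutative ring of endomorphisms of $V$.*

(a) *There is a $\mathcal T$-stable decomposition $V=\bigoplus V_v$, indexed by distinct functions $v:\mathcal T\to\mathbf Q\cup\{\infty\}$, such that each $a\in\mathcal T$ has slope $v(a)$ on $V_v$.*

(b) *If $V$ has no proper nonzero $\mathcal T$-stable subspace, then one norm is adapted to all nonzero elements of $\mathcal T$.*

*Proof.* We use the following remark twice. Let $\mathcal L=\{\nu\ge0\}$, and let $\varpi$ be a uniformizer of $\mathcal F$. A downward directed family of lattices in $\mathcal L$, none of which lies in $\varpi\mathcal L$, has nonzero intersection. Indeed, the images of the lattices in each of the finite length modules $\mathcal L/\varpi^n\mathcal L$ stabilize, and one passes to the inverse limit.

(a) Consider first a single $a\neq0$ under which $V$ is simple. Choose a basis $x,ax,\dots,a^{d-1}x$, and write $a^dx=\sum\lambda_ia^ix$. Put $s=\min\nu(\lambda_i)/(d-i)$, and declare the basis orthogonal with $\nu(a^ix)=is$. Then $a$ raises the norm by at least $s$, and the companion matrix $\bar a$ is not nilpotent.

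The lattices $\{z:\nu(a^{-n}z)+ns\ge0\}$ therefore decrease with $n$, and none lies in $\varpi\mathcal L$. By the remark, the subspace of those $z$ for which $\nu(a^{-n}z)+ns$ is bounded below for $n\geq0$ is nonzero. It is stable under $a$, so it equals $V$. Thus $a$ has slope $s$, and the denominator of $s$ is at most $d$.

If $a',a''$ have different slopes, the map $\phi\mapsto a'\phi-\phi a''$ is inverted by a geometric series. So there are neither homomorphisms nor nonsplit extensions between different slopes. An extension of two spaces of the same slope again has this slope, as one sees by rescaling the norm on the subspace. This gives a decomposition of an arbitrary $V$ according to the slopes of $a$, stable under everything commuting with $a$. Repeating this for the elements of $\mathcal T$ proves (a).

(b) Every nonzero element of $\mathcal T$ is now invertible and has a slope. The norms (3.1) attached to finite sets of such elements form a downward directed family, with values in a fixed group $\frac1e\mathbf Z$. Each is at most $\nu$. Each agrees with $\nu$ at some nonzero vector, namely at $a^\beta x$ for a minimizing $\beta$.

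By the remark, their infimum is finite at some nonzero vector. The vectors where it is not $-\infty$ form a $\mathcal T$-stable subspace, which must be $V$. So the infimum is the required norm. $\square$

### 3.2. The transcendence degree

Fix a maximal ideal $\mathfrak m$ of $T$. Through Lemma 4.2 we write $M,T$ for $M_{\mathfrak m},T_{\mathfrak m}$. Apply Lemma 3.1 to
$$V=\mathcal F\otimes_\Omega\overline M=\bigoplus_vV_v .$$
Each $v$ is positive on $\mathfrak m$ and zero on the units of $T$.

Suppose that $y_1,\dots,y_j\in\mathfrak m$ have finite slopes on $V_v$, and choose a norm adapted to them. They induce commuting automorphisms $\bar y_i$ of the finite dimensional space $\mathrm{Frac}(S)\otimes_S\mathrm{gr}\,V_v$. By a *joint eigenvalue* we mean a system of eigenvalues $\eta=(\eta_i)$ of the $\bar y_i$ in an algebraic closure of $\mathrm{Frac}(S)$.

**Lemma 3.2** *For each $v$ there are $y_1,y_2\in\mathfrak m$ of finite slopes on $V_v$ such that, for every adapted norm and every joint eigenvalue, $\eta_1$ and $\eta_2$ are algebraically independent over $\mathbf F_p$.*

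*Proof.* Let $V'$ be a quotient of $V_v$ that is simple under $T$, with a norm as in Lemma 3.1(b). The image of $T$ in $\mathrm{End}(V')$ is a domain. Its fraction field $E$ acts on $V'$, and $v$ is a valuation on $E$. We claim that $\mathrm{gr}\,E$ has transcendence degree at least 2 over $\mathbf F_p$.

Suppose not. Let $x\in V'$ be a nonzero element of the image of $\overline M$. Nonzero elements of $\mathrm{gr}\,E$ and of $S$ act injectively on $\mathrm{gr}\,V'$. So the annihilator of $\sigma(x)$ in $\mathrm{gr}\,E\otimes S$ lies in a prime that meets both factors trivially. Modulo this prime, two of the variables, say $X_1,X_2$, are algebraically independent over $\mathrm{gr}\,E$. The symbols of the vectors
$$b_1^ib_2^jx\qquad(i+j\le n) \tag{3.3}$$
are thus linearly independent over $\mathrm{gr}\,E$. Any vectors with the same symbols are linearly independent over $E$.

On the other hand, by Proposition 2.3 and Nakayama's lemma, $\overline M/\mathfrak n^{n+C}\overline M$ is generated over $T$ by $O(n)$ elements. For a suitable $C$, we can therefore move the vectors (3.3) into an $E$-subspace of dimension $O(n)$ without changing their symbols. This is impossible for large $n$, and the claim follows.

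The units of $T$ have symbols algebraic over $\mathbf F_p$. So there are $y_1,y_2\in\mathfrak m$ whose symbols in $\mathrm{gr}\,E$ are algebraically independent. Let $P\ne0$ be a polynomial over $\mathbf F_p$, homogeneous for the weights $v(y_i)$. Then $P(y)$ has slope $\deg P$ on $V'$, and hence on $V_v$. By (3.2), $P(\bar y)$ is invertible. The ideal of relations between $\eta_1$ and $\eta_2$ is homogeneous, because it comes from an associated prime of the graded module $\mathrm{gr}\,V_v$. It is therefore zero. $\square$

**Proposition 3.3** *Let $y_1,\dots,y_j\in\mathfrak m$ have finite slopes on $V_v$, with $y_1,y_2$ as in Lemma 3.2. Then all coordinates of every joint eigenvalue $\eta$ are algebraic over $\mathrm{Frac}(A)$.*

*Proof.* Put $u_i=v(y_i)$, and let $\mathfrak p\subset S[Y]$ be the kernel of $Y\mapsto\eta$.

We first show that $\mathfrak p$ lies in the support of $\mathrm{gr}_u\overline M$. Let $\theta$ be a homogeneous element of the annihilator, and let $\tilde\theta\in\Omega[Y]$ have symbol $\theta$. For some $\gamma>0$,
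$$\tilde\theta^n\overline M\subset\mathrm{Fil}_u^{n(\deg\theta+\gamma)}\overline M .$$
By (2.1), the image of $\mathrm{Fil}_u^i\overline M$ in $V_v$ has norm at least $i-C$. So the symbol of any vector in the image of $\overline M$ is killed by a power of $\theta(\bar y)$. These symbols span $\mathrm{Frac}(S)\otimes\mathrm{gr}\,V_v$, whence $\theta\in\mathfrak p$. It follows that $M$ has a basis vector $x$ whose class in $\mathrm{gr}_u^0\overline M$ has annihilator contained in $\mathfrak p$.

Fix $w=w_m$ so large that Lemma 2.1(a) holds. We claim that no three of the elements $\eta_1,\dots,\eta_j,\sigma(\Delta)$ are algebraically independent over $\mathbf F_p(\pi)$.

Suppose that three are, and let $Z_1,Z_2,Z_3$ be the corresponding operators among $y_1,\dots,y_j,\Delta$. Let $P$ be a polynomial of degree $\le d$ over $\mathbf Z_p$ that has a unit coefficient. As an element of $\Lambda_{u,w}$, the operator $P(Z)$ has weight at most $Cd$, and its symbol lies outside $\mathfrak p[\pi^{\pm1}]$. By Lemma 2.1(a), the distribution $\mu=P(Z)x$ has weight at most $Cd$ in $M_{u,w}$. Consequently
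$$\nu_w(\mu)\le Cd .$$
For the $w'$ of Lemma 1.1 we trivially have $\nu_{w'}(\mu)\ge-Cd$. That lemma shows that $\mu$ does not annihilate $\mathcal P_n$ for $n=C'd$, where $C'$ is a large integer independent of $d$ and $P$.

The monomials of degree $\le d$ in $Z_1,Z_2,Z_3$ are therefore linearly independent on $\mathcal P_{C'd}$. There are at least $d^3/6$ of them, which contradicts (1.2) for large $d$. This proves the claim.

Since $\eta_1,\eta_2$ are independent, all the $\eta_i$ are algebraic over $\mathbf F_p(\eta_1,\eta_2)$, and $\sigma(\Delta)$ is algebraic over $\mathbf F_p(\eta_1,\eta_2,\pi)$. The variable $\pi$ is transcendental over $\mathrm{Frac}(S)(\eta)$. Hence the coefficients of $\sigma(\Delta)$ with respect to $\pi$ are algebraic over $\mathbf F_p(\eta_1,\eta_2)$. By (2.2), so are $Q_0$ and $Q_1$. These two polynomials are algebraically independent, so they form a transcendence basis of $\mathbf F_p(\eta,Q_0,Q_1)$. $\square$

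## 4. Ideals of finite colength

The decomposition of $V$ involves denominators. For a quantitative application we need to know that their symbols can be taken in $A$, and that their order grows only linearly with the precision required. In this section $\nu$ denotes the norm on $V$ that extends the $\mathfrak n$-adic order of $\overline M$.

**Lemma 4.1** *Let $a\in\mathfrak m$, and let $u>0$ be a rational number different from all the $v(a)$. Form (2.1) for one variable $Y$ acting as $a$. Then $\mathrm{gr}_u\overline M$ is annihilated by $\alpha Y^j$ for some $j\geq0$ and some nonzero homogeneous $\alpha\in A$.*

*Proof.* The $\Omega[[Y]]$-module $\overline M$ is the cokernel of the square matrix $\Theta=a-Y$. Let $\mathcal F'$ be the completed skew field of fractions of $\Omega[[Y]]$. For a suitable norm on $\mathcal F'\otimes V_v$, the symbol of $\Theta$ is $\bar a$ if $v(a)<u$, and $-Y$ if $v(a)>u$. So $\Theta$ is invertible over $\mathcal F'$. By (3.2) and Proposition 3.3,
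$$\sigma(\det\Theta)=\rho\,Y^i,\qquad\text{with $\rho\neq0$ algebraic over }\mathrm{Frac}(A). \tag{4.1}$$

Let $\mathfrak q$ be a minimal prime in the support of $\mathrm{gr}_u\overline M$. It suffices to show that $\mathfrak q$ contains $Y$ or meets $A\setminus\{0\}$.

Let $\mathcal R\subset\mathcal F'$ be the microlocalisation at $\mathfrak q$, that is, the closure of the ring of fractions whose denominators have symbols outside $\mathfrak q$. We use the following standard facts from [16]. The graded objects of $\mathcal R$ and of $\mathcal R\otimes\overline M$ are the homogeneous localisations at $\mathfrak q$ of $S[Y]$ and of $\mathrm{gr}_u\overline M$. The graded module of an Ext group is a subquotient of the Ext group of the graded modules. In particular $\mathcal R\otimes\overline M\ne0$, so $\Theta$ is not invertible over $\mathcal R$. This excludes $\mathfrak q=0$.

If $\mathfrak q$ had height at least 2, we would get $\mathrm{Ext}^1_{\mathcal R}(\mathcal R\otimes\overline M,\mathcal R)=0$. Then $\Theta$ would have a one-sided inverse over $\mathcal R$, which would have to equal its inverse over $\mathcal F'$. So $\mathfrak q$ has height one.

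The ring $\mathcal R$ is then Euclidean for the function $\mathrm{ord}_{\mathfrak q}\circ\sigma$: one divides symbols as long as this is possible, and the process stops or converges. Row operations make $\Theta$ triangular, and some diagonal entry is not a unit. Therefore $\mathrm{ord}_{\mathfrak q}\,\sigma(\det\Theta)>0$.

If $\mathfrak q\cap A=0$, then $\mathrm{ord}_{\mathfrak q}$ is trivial on $\mathrm{Frac}(A)$, and so it vanishes at $\rho$. In that case (4.1) gives $Y\in\mathfrak q$. $\square$

Let $e_v$ denote the projection of $V$ onto $V_v$.

**Lemma 4.2** *There are a nonzero homogeneous $\alpha\in A$, constants $\gamma,C>0$, and elements $\lambda_n\in\Omega$ with $\sigma(\lambda_n)=\alpha^n$, with the following property. For all $x\in\overline M$, all $v$ and all $n\ge1$ there is $x_v\in\overline M$ such that*
$$\nu(\lambda_ne_vx-x_v)\ \ge\ \nu(\lambda_nx)+\gamma n-C. \tag{4.2}$$

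*Proof.* Call a projection *tame* if it has this approximation property for some $\alpha,\lambda_n,\gamma,C$. Complements of tame projections are tame. By multiplying the respective $\lambda_n$, one sees that products of commuting tame projections are tame, and that finitely many tame projections admit common data.

Any two functions $v$ differ at some $a\in\mathfrak m$. It is therefore enough to treat, for $a$ and $u$ as in Lemma 4.1, the projection $e$ onto the sum $V^-$ of the $V_v$ with $v(a)<u$. Let $V^+$ be its kernel.

Choose $\lambda\in\Omega$ whose symbol is the $\alpha$ of Lemma 4.1. For some $\gamma>0$, the operator $\lambda a^j$ raises the filtration (2.1) by at least $\deg\alpha+ju+\gamma$. Put $i_0=\nu(\lambda^nx)+\gamma n$. Applying this operator $n$ times gives a finite sum
$$a^{jn}\lambda^nx=\sum_{i\ge0}a^ix_i,\qquad x_i\in\overline M,\quad\nu(x_i)\ge i_0+(jn-i)u .$$
Set $x'=\sum_{i\ge jn}a^{i-jn}x_i\in\overline M$.

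On $V^+$ the slopes of $a$ exceed $u$, so the $V^+$-component of $x'$ has norm at least $i_0-C$. On $V^-$ the operator $a$ is invertible with slopes below $u$, so
$$e(\lambda^nx-x')=\sum_{i<jn}a^{i-jn}ex_i$$
also has norm at least $i_0-C$. Together these give $\nu(\lambda^nex-x')\ge i_0-C$. $\square$

We return to the full module $M$ and the full algebra $T$. For a finite field $\mathbf F$ of characteristic $p$, a subscript $\mathbf F$ denotes the tensor product with $\mathbf F$.

**Proposition 4.3** *There is a constant $C$, independent of $\mathbf F$, with the following property. If $I\subset T_{\mathbf F}$ is an ideal with $\dim_{\mathbf F}T_{\mathbf F}/I\le n$, where $n\geq1$, then the $\mathfrak n$-adic graded module $\mathrm{gr}(M_{\mathbf F}/IM_{\mathbf F})$ is annihilated by a nonzero homogeneous $R\in A_{\mathbf F}$ of degree at most $C\sqrt n$.*

*Proof.* We may treat one maximal ideal of $T$ at a time and multiply the results. For each $v$ fix $y_1,y_2$ as in Lemma 3.2, and fix an adapted norm on $V_v$. Let all these norms take values in $\frac1e\mathbf Z$. These choices do not depend on $\mathbf F$ or $I$, and we extend scalars to $\mathbf F$ throughout.

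Counting monomials gives a nonzero $P_v\in\mathbf F[Y_1,Y_2]$ of degree at most $d=\lceil\sqrt{2n}\,\rceil$ with $P_v(y)\in I$. Let $P_v^0$ be its homogeneous part of least weight, where $Y_i$ has weight $v(y_i)$. By Lemma 3.2, $P_v^0(\bar y)$ is invertible.

By Proposition 3.3, the algebra generated by $\bar y_1,\bar y_2$ over $\mathrm{Frac}(A)$ is finite dimensional. Fix a basis of it, and a common denominator $\beta\in A$ for the matrices of multiplication by $\bar y_1$ and $\bar y_2$. Multiplication by $\beta^dP_v^0(\bar y)$ then has a nonsingular matrix over $A_{\mathbf F}$ with entries of degree $O(d)$. The Cayley–Hamilton theorem gives an identity
$$R_0=P_v^0(\bar y)\,H_v(\bar y)\quad\text{on }\mathrm{gr}\,V_v, \tag{4.3}$$
where $H_v\in A_{\mathbf F}[Y_1,Y_2]$ and $R_0\in A_{\mathbf F}$ is nonzero of degree $O(d)$. Passing to a homogeneous component, we may assume that $R_0$ and $H_v$ are homogeneous. Multiplying these identities by suitable factors, we may assume that $R_0$ is the same for all $v$.

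Choose $\tilde R_0\in\Omega_{\mathbf F}$ and $\tilde H_v\in\Omega_{\mathbf F}[Y]$ with symbols $R_0$ and $H_v$, and put
$$\theta_v=\tilde R_0-P_v(y)\tilde H_v(y).$$
This operator preserves $M_{\mathbf F}$ and does not lower $\nu$. On $M_{\mathbf F}/IM_{\mathbf F}$ it acts as $\tilde R_0$. By (4.3), it raises the adapted norm of $V_v$ by at least $\deg R_0+1/e$. The two norms on $V_v$ differ by a bounded amount. So there is a fixed integer $j$ such that
$$\nu(\theta_v^jz)>\nu(z)+j\deg R_0\qquad(0\ne z\in V_v). \tag{4.4}$$

Choose $m=O(d)$ with $\gamma m-C>j\deg R_0$, where $\gamma,C$ are the constants of Lemma 4.2. Put
$$R=R_0^j\alpha^m .$$
This is a nonzero element of $A_{\mathbf F}$ of degree $O(\sqrt n)$.

Let $x$ be a basis vector of $\overline M$, and choose the $x_v$ as in (4.2), with $m$ in place of $n$. Each error $\lambda_me_vx-x_v$ has norm greater than $\deg R$. Hence
$$\tilde R_0^j\lambda_mx\equiv\sum_v\tilde R_0^jx_v\equiv\sum_v\theta_v^jx_v\pmod{IM_{\mathbf F}+\mathfrak n^{\deg R+1}M_{\mathbf F}} .$$
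Moreover
$$\theta_v^jx_v=\theta_v^j(\lambda_me_vx)-\theta_v^j(\lambda_me_vx-x_v).$$
Both terms on the right have norm greater than $\deg R$, the first one by (4.4). Thus $\theta_v^jx_v\in\mathfrak n^{\deg R+1}M_{\mathbf F}$, and $R$ annihilates the class of $x$ in degree zero of $\mathrm{gr}(M_{\mathbf F}/IM_{\mathbf F})$. These classes generate the module. $\square$

## 5. Counting the nonvanishing central values

We shall use Proposition 2.3 at level $N$ and Proposition 4.3 at level $N\ell$. The first lemma says that a large space of eigenforms modulo $p$ extends far along some rational line.

**Lemma 5.1** *There is $c>0$ with the following property. Let $W$ be a $K_0$-equivariant quotient of $(M_N/\mathfrak rM_N)_{\mathbf F}$ of finite dimension $d\ge1/c$. For $x\in\mathcal X_N$ let $J_x\subset S_{\mathbf F}$ be the annihilator of the class of $\delta_x$ in $\mathrm{gr}^0W$. Then there are a point $x$ and a rational line $l$ such that all forms in $J_x$ of degree less than $cd$ vanish on $l$.*

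*Proof.* Put $h=|\mathcal X_N/K|$. The module $\mathrm{gr}\,W$ is generated by the classes of $h$ Dirac measures, so $\dim S_{\mathbf F}/J_x\ge d/h$ for some $x$. Let $J$ be the ideal of the union of the rational lines. By Proposition 2.3, $J^a\subset J_x$ for a fixed $a$. In particular, the Hilbert function of $S_{\mathbf F}/J_x$ is bounded by a fixed $C$.

Suppose that for each rational line $l$ the ideal $J_x$ contains a form of degree less than $n$ that is nonzero on $l$. Multiplying by linear forms, we obtain an element of $J_x$ of degree $n+p$ that is nonzero on $l$ and zero on the other $p$ lines. So $J_x+J$ contains all forms of degree $n+p$, and $J_x$ contains all forms of degree $a(n+p)$. This gives $d/h\le Ca(n+p)$, which proves the lemma. $\square$

Let $w_\ell\in G(\mathbf Q_\ell)$ be the Atkin–Lehner element normalizing $R_{N\ell}$. It also occurs in the formula of [3, Lemma 5.6] when a prime divides only one of the three levels. We have two $K_0$-equivariant maps $\mathcal X_{N\ell}\to\mathcal X_N$, given by $x\mapsto x$ and $x\mapsto xw_\ell$.

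**Lemma 5.2** *Let $\ell$ be sufficiently large in terms of $N$ and $p$. Then every pair $(x_1,x_2)\in(\mathcal X_N/K)^2$ with $\chi(x_1)\chi(x_2)=\chi(w_\ell)$ is of the form $(x,xw_\ell)$ with $x\in\mathcal X_{N\ell}$.*

*Proof.* The pairs of this form are those at which the matrix of the $\ell$-th Hecke operator on $\mathcal X_N/K$ is nonzero. On the orthogonal complement of $1$ and $\chi$, the eigenvalues of this symmetric matrix come from cusp forms of weight 2. They have absolute value at most $2\sqrt\ell$. The entry at $(x_1,x_2)$ is therefore
$$\frac{\ell+1}{|\mathcal X_N/K|}\bigl(1+\chi(w_\ell)\chi(x_1)\chi(x_2)\bigr)+O(\sqrt\ell).\qquad\square$$

We can now prove the main result.

**Theorem 5.3** *Let $N>1$ be square free, and let $p\ge5$ be a prime not dividing $N$. For every sufficiently large prime $\ell$ there is $c=c(N,p,\ell)>0$ such that the following holds.*

*Let $f_1,f_2$ be any two newforms with trivial character, of weights $k_1,k_2$, whose levels divide $N$ and are not coprime. Put $k=\min(k_1,k_2)$, and let $r\ge0$ satisfy $kp^r\ge1/c$. Then there are at least*
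$$c\,k^2p^{2r}$$
*newforms $f_3$ with trivial character, of level dividing $N\ell p^{2r}$ and of weight $k_3$ in the range $|k_1-k_2|<k_3<k_1+k_2$, for which*
$$L(\tfrac12,f_1\times f_2\times f_3)\neq0 .$$

*Proof.* Take for $q$ a common prime divisor of the two levels. There are only finitely many choices of $q$, so the constants may depend on it. Let $E_i$ be the eigenspace of $f_i$ in the algebraic functions of level $r$ on $\mathcal X_N$. It is stable under $K_0$, and by (1.1) its dimension is at least $(k_i-1)p^r$.

Decompose the functions
$$x\longmapsto\varphi_1(x)\varphi_2(xw_\ell),\qquad\varphi_i\in E_i, \tag{5.1}$$
on $\mathcal X_{N\ell}$ into Hecke eigenforms. Let $n$ be the number of systems of eigenvalues that occur. All but at most two of them belong to newforms $f_3$ of level dividing $N\ell p^{2r}$.

For each such $f_3$, the integral over $G(\mathbf Q)\backslash G(\mathbf A)$ of a product of three automorphic forms belonging to $f_1,f_2,f_3$ is nonzero. The weights are then balanced, by the Clebsch–Gordan rule for $G(\mathbf R)$. By the theorem of Harris and Kudla [12], [13], a nonzero trilinear period implies $L(\frac12,f_1\times f_2\times f_3)\ne0$. For $r=0$ the exact value is given in [3, Theorem 5.7]. It remains to bound $n$ from below.

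Choose a finite extension of $\mathbf Q_p$ containing all the eigenvalues in question. Let $\mathcal O$ be its ring of integers and $\mathbf F$ its residue field. Let $\tilde I\subset T_{N\ell}\otimes\mathcal O$ be the annihilator of the functions (5.1). The quotient by $\tilde I$ is free of rank $n$ over $\mathcal O$, so the image $I$ of $\tilde I$ in $(T_{N\ell})_{\mathbf F}$ has colength $n$. Proposition 4.3 provides a nonzero homogeneous $R\in A_{\mathbf F}$ with
$$\deg R\le C\sqrt{n+1},\qquad R\cdot\mathrm{gr}\bigl((M_{N\ell})_{\mathbf F}/I(M_{N\ell})_{\mathbf F}\bigr)=0. \tag{5.2}$$

Reduce the $\mathcal O$-valued functions in $E_i$ to functions with values in $\mathbf F$. This gives a space of the same dimension as $E_i$, annihilated by the radical of $T_N$. Its dual $W_i$ is a $K_0$-equivariant quotient of $(M_N/\mathfrak rM_N)_{\mathbf F}$. Lemma 5.1 gives points $x_i$ and rational lines $l_i$ such that the forms in $J_{x_i}$ of degree less than $m=\lceil c'kp^r\rceil$ vanish on $l_i$. Here $c'>0$ is fixed.

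Replacing $x_2$ by a $K_0$-translate moves $l_2$ accordingly. Each of the two cosets of $PSL_2(\mathbf F_p)$ in $PGL_2(\mathbf F_p)$ moves $l_2$ to every rational line, and $\chi$ distinguishes the two cosets. We may thus assume that $l_1\ne l_2$ and $\chi(x_1)\chi(x_2)=\chi(w_\ell)$. The ideals $J_{x_i}$ depend only on the classes of the $x_i$ modulo $K$. By Lemma 5.2 we may therefore assume that $(x_1,x_2)=(x,xw_\ell)$ with $x\in\mathcal X_{N\ell}$.

Integration of the functions (5.1) defines a map
$$(M_{N\ell})_{\mathbf F}/I(M_{N\ell})_{\mathbf F}\longrightarrow W_1\otimes W_2,\qquad\delta_x\longmapsto\delta_{x_1}\otimes\delta_{x_2},$$
which is equivariant for the diagonal action of $K$. On the target, $b_i$ acts as $b_i\otimes1+1\otimes b_i+b_i\otimes b_i$. So on $\mathrm{gr}\,W_1\otimes\mathrm{gr}\,W_2$ the variable $X_i$ acts as $X_i\otimes1+1\otimes X_i$. By (5.2), the polynomial $R(\xi_1+\xi_2)$ annihilates the class of $\delta_{x_1}\otimes\delta_{x_2}$. In other words, it is zero in
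$$S_{\mathbf F}/J_{x_1}\otimes S_{\mathbf F}/J_{x_2}.$$

Let $\xi_i^0$ span $l_i$. Restriction to $l_1\times l_2$ maps the last ring onto $\mathbf F[z_1,z_2]/(z_1^m,z_2^m)$. Hence
$$R(z_1\xi_1^0+z_2\xi_2^0)\in(z_1^m,z_2^m).$$
Since $l_1\ne l_2$, this homogeneous polynomial is nonzero by Lemma 2.2. Its degree is therefore at least $m$. With (5.2) we obtain
$$C\sqrt{n+1}\ \ge\ \deg R\ \ge\ c'kp^r,$$
and the theorem follows. $\square$

For $r=0$ the prime $p$ disappears from the statement, and we take it to be the least prime $p\ge5$ not dividing $N$.

**Corollary 5.4** *Fix $N$, a sufficiently large prime $\ell$, and $\kappa\ge1$.*

(a) *Let $f_1,f_2$ be as in Theorem 5.3, with $k_2\le k_1\le\kappa k_2$ and $k_2$ large. Then $L(\frac12,f_1\times f_2\times f_3)\ne0$ for a positive proportion of the newforms $f_3$ of balanced weight and level dividing $N\ell$. The proportion is bounded below in terms of $N,\ell,\kappa$ alone.*

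(b) *For every newform $f$ with trivial character, level $N$ and large weight $k$, there are $\gg_{N,\ell}k^2$ newforms $g$ of level dividing $N\ell$ and weight less than $2k$ such that both $L(\frac12,g)$ and $L(\frac12,\mathrm{Sym}^2f\times g)$ are nonzero.*

*Proof.* There are $O(k_1^2)$ newforms of level dividing $N\ell$ and weight below $2k_1$, which gives (a). Part (b) follows from the factorization $L(s,f\times f\times g)=L(s,g)L(s,\mathrm{Sym}^2f\times g)$ into entire functions. $\square$

**Remark.** The hypothesis that the levels are not coprime cannot be dropped. Without it, at every finite place one of $f_1,f_2$ is an unramified principal series, so all finite local root numbers are $+1$ by [20]. In the balanced range the global root number is then $-1$, and every central value vanishes.

The theorem does not give the expected density one, and the proof yields no useful numerical value of $c$. It does not allow $k_3$ to be prescribed. In the situation of Corollary 5.4(a) it does show that there are $\gg k_1$ individual weights $k_3$, in each of which a positive proportion of the central values are nonzero. The auxiliary prime $\ell$ is needed only for Lemma 5.2, and we do not know how to remove it.
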